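\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\diver}{\operatorname{div}}
\allowdisplaybreaks

\title[Second order energy of dilute Bose gases]{Second order ground state energy of dilute Bose gases with two-body and three-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

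\begin{document}
\maketitle

\section*{Abstract}
We determine the thermodynamic ground state energy of a dilute Bose gas with repulsive two-body and three-body interactions to second order, in the regime where the three-body interaction contributes to the leading order. The correction consists of two explicit negative terms. One comes from a four-particle scattering problem, and the other couples the two potentials. When the two-body potential vanishes, this proves the second order expansion conjectured by Nam--Ricaud--Triay (2022) \cite{NRTreview}, whose analogue in the Gross--Pitaevskii regime is due to Brooks (2024) \cite{Brooks}. We also show that the leading order formula of Visconti (2024) \cite{Visconti} holds as soon as the range of the potentials is small compared with the distance between particles. All estimates are uniform in the strength of the potentials.

\tableofcontents

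\section{Introduction}

For a dilute Bose gas of density $\rho$ with a repulsive pair potential $V$, the ground state energy per unit volume is $4\pi a\rho^2$ to leading order, where $a$ is the scattering length. This goes back to Dyson \cite{Dyson} (upper bound) and Lieb--Yngvason \cite{LY} (lower bound). The next term, predicted by Lee, Huang and Yang, has been established as well; see \cite{YY,FS1,FS2,BBCOS}.

For a three-body potential $W$, Nam--Ricaud--Triay \cite{NRTground} found the leading order $b\rho^3/6$, where $b=b_{\mathcal M}(W)$ is the scattering energy. They conjectured \cite[Conjecture 8]{NRTreview} that
\begin{equation}\label{eq:conjecture}
e_{\mathrm{3B}}(\rho,W)=\frac16 b\rho^3\big(1+C(W)\rho+o(\rho)\big)
\end{equation}
as $\rho\to0$. Junge--Visconti \cite{JV} proved an upper bound for hard cores, with a relative error of order $\rho^{4/7}$. Brooks \cite{Brooks} derived the second order for smooth $W$ in the Gross--Pitaevskii regime, where the side of the box is of order $\rho^{-1}$, and left the thermodynamic limit as a prediction \cite[Remark 1]{Brooks}.

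When both potentials are present, Visconti \cite{Visconti} showed that the two leading terms add up:
\begin{equation}\label{eq:visconti}
e(\rho,V,W)=e_0(\rho)\big(1+\mathcal O(Y^\nu)\big),\qquad e_0(\rho)\coloneqq4\pi a\rho^2+\frac16b\rho^3,
\end{equation}
for some $\nu>0$. Here $Y=\rho\fa^3$ with $\fa=\max(a,\rho b)$, and the range of the potentials is assumed to be $\mathcal O(\fa)$.

In this paper we relax that assumption and compute the next order in \eqref{eq:visconti}. The expansion \eqref{eq:conjecture} is the special case $V=0$.

\subsection{Model presentation}

The Hamiltonian of $N$ bosons on the three-dimensional torus $\Lambda_L$ of side $L$ is
\[
H_{N,L}=\sum_{i=1}^N-\Delta_i+\sum_{i<j}V_{ij}+\sum_{i<j<k}W_{ijk},
\]
where $V_{ij}=V(x_i-x_j)$ and $W_{ijk}=W(x_i-x_j,x_i-x_k)$. On the torus the potentials are periodised.

\begin{assumption}[Potentials]\label{ass}
The functions $0\le V\in L^1(\R^3)$ and $0\le W\in L^1(\R^6)$ vanish outside the ball of radius $R_0$. Moreover, $V_{12}$ and $W_{123}$ are invariant under permutations of the particles.
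\end{assumption}

We do not require $V$ to be radial. The quantity of interest is
\[
e(\rho,V,W)=\lim_{\substack{N\to\infty\\ N/L^3\to\rho}}L^{-3}\inf\sigma(H_{N,L}).
\]
As in \cite{NRTground,Visconti}, we refer to \cite{Ruelle} for the existence of the limit and its independence of the boundary conditions.

Let $X_k$ be the space of configurations of $k$ points in $\R^3$ modulo translations. It is Euclidean, of dimension $D_k=3k-3$, for the norm $|x|^2=\sum_i|x_i-\bar x|^2$, where $\bar x$ is the centre of mass. Its Laplacian is $\Delta=\sum_i\Delta_i$. We integrate on $X_k$ with the measure $\mathrm dx_2\cdots\mathrm dx_k$ at fixed $x_1$. The scattering length $a$ and the scattering energy $b$ of \cite{NRTground,Visconti} are then
\begin{equation}\label{eq:ab}
8\pi a=\inf_\omega\int_{X_2}|\nabla\omega|^2+V_{12}(1-\omega)^2,\qquad
b=\inf_\omega\int_{X_3}|\nabla\omega|^2+W_{123}(1-\omega)^2,
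\end{equation}
where $\omega$ ranges over $\dot H^1$. The zero-energy scattering solution of a potential $U\ge0$ on $X_k$ is
\[
f[U](x)=\lim_{t\to\infty}\big(e^{-t(-\Delta+U)}1\big)(x)=\E_x\exp\Big(-\int_0^\infty U(\sx(t))\dd t\Big),
\]
where $\sx$ is the Brownian motion with generator $\Delta$. We set $\omega_{ij}=1-f[V_{ij}]$ and $\omega_{ijk}=1-f[W_{ijk}]$, which are the minimisers in \eqref{eq:ab}, and
\[
\phi_3=f[V_{12}+V_{13}+V_{23}+W_{123}],\qquad
\phi_4^W=f[W_{123}+W_{124}+W_{134}+W_{234}].
\]
The second order of the energy is expressed through the two numbers
\begin{equation}\label{eq:coefficients}
\kappa(V,W)=\int_{X_3}\big(V_{12}\,\omega_{123}+W_{123}\,\omega_{12}\big)\phi_3,
\qquad
\gamma(W)=\int_{X_4}W_{123}\,\omega_{124}\,\phi_4^W.
\end{equation}

\subsection{Dilute regime}

We measure diluteness by $\varepsilon=\rho R_0^3$. Taking a cut-off function in \eqref{eq:ab} gives $a\le CR_0$ and $b\le CR_0^4$. Hence $Y\le C\varepsilon$ when $\varepsilon\le1$.

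The hypothesis $R_0\le C\fa$ of \eqref{eq:visconti} implies $\varepsilon\le CY$, so that case is contained in ours. It also implies $\rho b\le CY\fa$, so that the three-body term is smaller than the two-body term by a factor $Y$. For the two terms to be comparable one needs $a\simeq\rho b\le C\varepsilon R_0$. The range is then much larger than $\fa$, and this is the regime in which we compute the second order.

\subsection{Main result}

\begin{theorem}\label{th:main}
There are universal constants $c,C>0$ such that the following holds for all $V,W$ satisfying Assumption~\ref{ass} and all $\rho>0$ with $\varepsilon=\rho R_0^3\le c$.
\begin{enumerate}
\item[(i)] With $Y=\rho\max(a,\rho b)^3$,
\begin{equation}\label{eq:first}
e_0(\rho)\big(1-CY^{1/5}-C\varepsilon^{1/2}\big)\le e(\rho,V,W)\le e_0(\rho)\big(1+CY^{1/3}\big).
\end{equation}
\item[(ii)] If in addition $a\le C_0\rho R_0^4$, then
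\begin{equation}\label{eq:second}
e(\rho,V,W)=4\pi a\rho^2+\frac16b\rho^3-\frac12\kappa(V,W)\rho^3-\frac12\gamma(W)\rho^4+\mathcal O\big(\rho^4R_0^7\,\varepsilon^{1/19}\big),
\end{equation}
where the implied constant depends only on $C_0$.
\end{enumerate}
\end{theorem}

We make several comments.
\begin{enumerate}
\item The hypothesis of (ii) holds whenever $a\le C\rho b$. The coefficients satisfy $\kappa\le CaR_0^3$ and $\gamma\le CbR_0^3$ (Lemma~\ref{lem:overlap}).

\item For $V=0$ and fixed $W\ne0$ we obtain \eqref{eq:conjecture} with $C(W)=-3\gamma(W)/b$. Since $\omega_{124}$ and $\phi_4^W$ are positive almost everywhere, $C(W)<0$ for every such $W$. In \cite{Brooks} the coefficient is a combination of three terms of different signs, and is shown to be negative at weak coupling. We do not compare the two expressions here.

\item The potentials do not decouple at second order. Fix $V\neq0$ and a bounded $W\ne0$, and let $V_\alpha=\alpha^{-2}V(\cdot/\alpha)$. Lemma~\ref{lem:mixed} gives
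\[
\lim_{\alpha\to0}\frac{\kappa(V_\alpha,W)}{8\pi a(V_\alpha)}=\int_{\R^3}\big(1-f[W_{123}]^2\big)\big|_{x_1=x_2=0}\dd x_3>0.
\]
For $\alpha$ proportional to $\rho$, both corrections in \eqref{eq:second} are thus exactly of order $\rho^4$.

\item The theorem extends to measurable potentials with values in $[0,\infty]$, and in particular to hard cores. In that case $(\kappa,\gamma)$ denotes any limit point of the coefficients of $(\min(V,n),\min(W,n))$ as $n\to\infty$. See the beginning of Section~\ref{sec:scattering}.

\item The exponents are not meant to be optimal. For $W=0$ the Lee--Huang--Yang formula is more precise than \eqref{eq:first}. In the regime (ii), a Lee--Huang--Yang term $(\rho\fa)^{5/2}$ is $\mathcal O(\rho^4R_0^7\varepsilon)$, which is below the precision of \eqref{eq:second}.
\end{enumerate}

\subsection{Strategy of the proof}

Let $R_0=1$ and $a\lesssim\rho$. The lower bounds of \cite{LY,NRTground,Visconti} divide the gas into boxes of side $\ell$ below the Gross--Pitaevskii length $\rho^{-1}$. Dropping the interaction across the faces costs a fraction $\ell^{-1}\gg\rho$ of the energy, which exceeds the term we are after. We therefore evaluate the energy directly on the large torus.

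\medskip\noindent\textit{Lower bound.}
We work with a grand canonical ground state. Its correlation functions are almost subharmonic, by a version of the Schr\"odinger inequality of M.~and T.~Hoffmann-Ostenhof \cite{HO}. A related argument was used by Lieb--Seiringer \cite{LS}, and then in \cite{NRTcond}, to bound collision probabilities in the Gross--Pitaevskii regime. We deduce that the $k$-point function is at most $C\rho^k$, uniformly in $L$, and that it is nearly constant on average at scales between $\rho^{-1/3}$ and $\rho^{-1}$.

Next we factor out a Jastrow function \cite{Jastrow} whose range is much larger than $\rho^{-1/3}$. This replaces $V$ and $W$ by soft potentials, which give $e_0(\rho)$ by convexity. It also leaves a nonnegative kinetic term and cross terms between the Jastrow factors. Cross terms with one common particle are negligible, because they integrate to zero against constants. Those with two common particles combine with the kinetic term to give $\kappa$ and $\gamma$, through a Dyson lemma for clusters of three and four particles. The idea of sharing the kinetic energy among isolated clusters of different sizes is taken from \cite{Visconti}, which builds on \cite{NRTground,NRTcond}.

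\medskip\noindent\textit{Upper bound.}
The trial state is $e^{-\tau H_{N,L}/2}1$. Its energy is an average of the potential alone, as in Lieb's formula for the ground state energy \cite{Lieb}. By the Feynman--Kac formula, this average is taken in a classical repulsive gas of Brownian paths. Elementary correlation inequalities, of the kind found in \cite{Ruelle}, then suffice.

\medskip\noindent\textbf{Organisation of the paper.}
Section~\ref{sec:scattering} contains the few-body estimates. The lower bounds are proved in Section~\ref{sec:lower} and the upper bounds in Section~\ref{sec:upper}.

\medskip\noindent\textbf{Notations.}
We write $[k]=\{1,\dots,k\}$. A \emph{link} is a set of two or three particle labels. The letters $A,B$ always denote links, and sums over $A\ne B$ run over ordered couples. We write $x_A\in X_{|A|}$ for the configuration of the particles in $A$, and $U_A$ for $V_{ij}$ or $W_{ijk}$. On $X_k$, the heat kernel is $K_s$ and the Green function is $G=\int_0^\infty K_s\dd s$. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $\chi_r(x)=\chi(|x|/r)$. Constants $c,C$ are universal, except that they may depend on $C_0$ when the hypothesis of Theorem~\ref{th:main}(ii) is in force.

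\section{Scattering energy}\label{sec:scattering}

By scaling we take $R_0=1$, so that $\varepsilon=\rho$ and $a,b\le C$. We may assume $\fa>0$. In the proof of (ii) we may also assume that $\rho$ is small in terms of $C_0$, since otherwise \eqref{eq:second} follows from \eqref{eq:first} by enlarging the constant. We put
\[
\mu=e_0'(\rho)=8\pi a\rho+\tfrac12b\rho^2,\qquad\text{so that}\quad \tfrac12\rho\fa\le\mu\le C\rho\fa.
\]

It is enough to treat bounded potentials. Indeed, replace $V,W$ by $\min(V,n),\min(W,n)$. The scattering solutions converge monotonically as $n\to\infty$. The infima \eqref{eq:ab} converge by lower semicontinuity. The coefficients \eqref{eq:coefficients} converge by dominated convergence, because $\omega_{123}\le C(1+|x|)^{-4}$. The lower bounds pass to the limit since truncation lowers the energy. The upper bounds will be proved on every torus with $L\ge\rho^{-1}$ and $N=\rho L^3$, and there the ground state energies converge by monotone convergence of forms and compactness. Integrability of $V,W$ was used only for the convergence of \eqref{eq:coefficients}, which justifies the fourth comment above.

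\emph{From now on $V$ and $W$ are bounded.} Except in Lemma~\ref{lem:mixed}, no constant depends on their size.

\subsection{Two-body and three-body scattering solutions}

Let $U$ be a sum of potentials $U_A$ with $A\subset[k]$. Then $G*U$ is bounded. By Jensen's inequality and the Markov property, $f=f[U]$ is bounded away from zero, is invariant under $e^{-t(-\Delta+U)}$, and satisfies $1-f=G*(Uf)$. In particular $f\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $\Delta f=Uf$. We set
\[
f_A=f[U_A]=1-\omega_A,\qquad g_A=U_Af_A,\qquad \cU_k=\sum_{A\subset[k]}U_A,\qquad\phi_k=f[\cU_k].
\]
The definition of $f[\cdot]$ gives $0\le f[U]-f[U+U']\le1-f[U']$. Therefore
\begin{equation}\label{eq:union}
1-\phi_k\le\sum_{A\subset[k]}\omega_A,\qquad 0\le f_A-\phi_k\le\sum_{B\subset[k],\,B\ne A}\omega_B.
\end{equation}

Let $\beta_A=8\pi a$ for pairs and $\beta_A=b$ for triples. Let $D=D_{|A|}\in\{3,6\}$. On $X_{|A|}$, the function $g_A\ge0$ is supported in the unit ball, $\int g_A=\beta_A$, $\omega_A=G*g_A$ and $\int|\nabla\omega_A|^2\le\beta_A$. Using also Hardy's inequality, we see that the majorant
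\[
\eta_A=|\nabla\omega_A|+\frac{\omega_A}{1+|x_A|}+\frac{\beta_A}{(1+|x_A|)^{D-1}}
\]
satisfies, for $s\ge1$,
\begin{equation}\label{eq:eta}
\int\eta_A^2\le C\beta_A,\qquad\int_{|x_A|\le s}\eta_A\le C\beta_As,\qquad\eta_A\le C\beta_A|x_A|^{1-D}\ \text{ if }|x_A|\ge2.
\end{equation}
The explicit form of the heat kernel gives $\|e^{s\Delta}\omega_A\|_\infty\le C\beta_As^{1-D/2}$ for $s>0$. For $s\ge1$ it gives
\begin{equation}\label{eq:heat}
|\nabla e^{s\Delta}g_A|\le C\beta_As^{-1/2}K_{2s},\qquad\int_s^\infty|\nabla e^{t\Delta}g_A|\dd t\le C\beta_A(\sqrt s+|x_A|)^{1-D}.
\end{equation}

Let $k\in\{3,4\}$. We call a couple $A\ne B$ of links in $[k]$ \emph{principal} if $|A\cap B|=2$ and $A\cup B=[k]$. For $k=3$ this means a pair and the triple, and for $k=4$ it means two triples.

\begin{lemma}[Overlap integrals]\label{lem:overlap}
We have $\kappa\le Ca$ and $\gamma\le Cb$. Let $s\ge10$. If $(A,B)$ is principal, then, on $X_k$,
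\begin{equation}\label{eq:principal}
\int\eta_A\eta_B\le C\sqrt{\beta_A\beta_B},\qquad\int_{|x|\ge s}(\eta_A\eta_B+\omega_Ag_B)\le\frac{C\beta_A\beta_B}{s}.
\end{equation}
For the other couples $A\ne B$,
\begin{equation}\label{eq:nonprincipal}
\int_{|x|\le s}(\eta_A\eta_B+\omega_Ag_B)\le
\begin{cases}Ca^2s^2&\text{if }k=3,\\ C\sqrt a\,s^6&\text{if }k=4.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $(A,B)$ be principal, with $A\cap B=\{1,2\}$. If $A$ is a triple, the integral of $\omega_A$ over its third particle is at most $C$, so $\int\omega_Ag_B\le C\beta_B$. Moreover $\int\omega_Ag_B=\int g_A\omega_B$ by symmetry of $G$. Since $U_B\phi_3\le g_B$ and $W_{123}\phi_4^W\le g_{123}$, the bounds on $\kappa$ and $\gamma$ follow.

Let $\bar\eta_A$ be the function on $X_2$ obtained by integrating $\eta_A$ over the third particle, if there is one. It satisfies \eqref{eq:eta} with $D=3$, and the Cauchy--Schwarz inequality gives the first bound in \eqref{eq:principal}. If $|x|\ge s$, one of the two links, say $A$, is a triple with $|x_A|\ge s/3$. On that set, integrating $\eta_A$ over the third particle gives at most $C\beta_A(s+|x_1-x_2|)^{-2}$. The integral of this against $\bar\eta_B$ is at most $C\beta_A\beta_B/s$. For the term $\omega_Ag_B$ we have $|x_B|\le1$, so the large triple must be $A$. Integrating $\omega_A$ over its third particle then gives at most $C\beta_A/s$.

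For $k=3$, a non-principal couple consists of two pairs. After enlarging the domain to $\{|x_A|,|x_B|\le s\}$ the integrals factorise, and \eqref{eq:eta} applies. For $k=4$, one of the links is a pair. We use Cauchy--Schwarz and $\int_{|x|\le s}\eta_A^2\le C\beta_As^6$. Finally, $\int_{|x|\le s}\omega_Ag_B$ is at most $Cas^6$ if $B$ is a pair, at most $Cas^3$ if $A\subset B$, and at most $Cas^2$ otherwise.
\end{proof}

\subsection{Three-particle and four-particle scattering problems}

For $k\in\{3,4\}$, with sums over links in $[k]$, define
\[
\sigma_k=\sum_AU_A(f_A-\phi_k)\ge0,\qquad w_k=\phi_k-1+\sum_A\omega_A=G*\sigma_k,\qquad\Theta_k=\sum_{A\ne B}\eta_A\eta_B.
\]
We also set
\[
d_3=3\kappa,\qquad d_4=12\gamma,\qquad\delta_3(r)=\frac ar+a^2r^2,\qquad\delta_4(r)=\frac1r+\sqrt a\,r^6.
\]
By Lemma~\ref{lem:overlap},
\begin{equation}\label{eq:shell}
\int_{r\le|x|\le2r}\Theta_k\le C\delta_k(r)\qquad(r\ge10).
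\end{equation}
The next lemma identifies $d_k$ in two ways. The first is needed for the upper bound and the second for the lower bound.

\begin{lemma}[Mass and flux]\label{lem:flux}
For $k\in\{3,4\}$ and $r\ge10$,
\begin{gather}
\Big|\int\chi_r\sigma_k-d_k\Big|\le C\delta_k(r),\label{eq:mass}\\
\int|\nabla\chi_r||\nabla w_k|\le d_k+C\delta_k(r),\qquad\int\chi_r|\nabla w_k|\le Cr\big(d_k+\delta_k(r)\big).\label{eq:flux}
\end{gather}
\end{lemma}

\begin{proof}
Put $v_A=f_A-\phi_k$. The scattering equations give
\[
\omega_A\Delta v_A-v_A\Delta\omega_A=U_Av_A-\sum_{B\ne A}\omega_AU_B\phi_k.
\]
We multiply by $\chi_r$, integrate by parts and sum over $A$. By \eqref{eq:union} and \eqref{eq:shell},
\[
\Big|\int\chi_r\Big(\sigma_k-\sum_{A\ne B}\omega_AU_B\phi_k\Big)\Big|
=\Big|\sum_A\int v_A(\omega_A\Delta\chi_r+2\nabla\chi_r\cdot\nabla\omega_A)\Big|\le C\delta_k(r).
\]
Since $U_B\phi_k\le g_B$, the non-principal couples contribute $\mathcal O(\delta_k(r))$ by \eqref{eq:nonprincipal}.

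For $k=4$ we next replace $\phi_4$ by $\phi_4^W$. The difference $v=\phi_4^W-\phi_4$ satisfies $0\le v\le\sum_{|A|=2}\omega_A$ and
\[
\sum_{|B|=3}U_Bv=\Delta v+\sum_{|A|=2}U_A\phi_4\le\Delta v+\sum_{|A|=2}g_A.
\]
Testing with $\chi_r$ shows that the replacement costs at most $Car^6$. Finally, \eqref{eq:principal} removes $\chi_r$ from the principal terms. By permutation symmetry they add up to $3\kappa$ or $12\gamma$. This proves \eqref{eq:mass}.

By scaling, $\int|\nabla\chi_r||\nabla w_k|\le\int\sigma_k(y)I(y/r)\dd y$, where $I=|\nabla\chi_1|*|\nabla G|$. The function $I$ is radial, bounded, smooth near $0$, and $\mathcal O(|y|^{1-D_k})$. As $\chi_1$ and $G$ are radially nonincreasing, $I(0)=\int\nabla\chi_1\cdot\nabla G=1$. Thus
\[
I(y)\le\chi_1(y)+C\min(|y|^2,|y|^{1-D_k}).
\]
Applying \eqref{eq:mass} at the radii $2s$ and $s/2$ gives $\int_{s\le|y|\le2s}\sigma_k\le C\delta_k(s)$ for $s\ge20$. Also $\int_{|y|\le20}\sigma_k\le d_k+C\delta_k(20)\le Cr\delta_k(r)$. Since $D_3-1=5$ and $D_4-1=8$, summing over dyadic shells yields
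\[
\int\sigma_k(y)\min\big(|y/r|^2,|y/r|^{1-D_k}\big)\dd y\le C\delta_k(r).
\]
Together with \eqref{eq:mass}, this proves the first bound in \eqref{eq:flux}. The second follows in the same way from $\chi_r*|\nabla G|\le Cr\min(1,|y/r|^{1-D_k})$.
\end{proof}

The following lemma is used only in the third comment on Theorem~\ref{th:main}.

\begin{lemma}[The mixed coefficient]\label{lem:mixed}
We have $|\kappa-\int_{X_3}g_{12}(1-f_{123}^2)|\le C_Wa^{3/2}$, where $C_W$ depends only on $\|W\|_\infty$.
\end{lemma}

\begin{proof}
Test $\Delta\phi_3=\cU_3\phi_3$ with $\chi_r\omega_{12}\omega_{123}$. The terms with derivatives of $\chi_r$ are $\mathcal O(a/r)$. As $r\to\infty$ we obtain
\[
\kappa=2\int\phi_3\nabla\omega_{12}\cdot\nabla\omega_{123}-\int(V_{13}+V_{23})\phi_3\,\omega_{12}\omega_{123}.
\]
The last integral is at most $2\int g_{13}\omega_{12}\omega_{123}\le Ca^2$. Next, $|\nabla\omega_{123}|\le C_W(1+|x|)^{-5}$. In $L^2(X_3,(1+|x|)^{-5}\mathrm dx)$, the norms of $\omega_{ij}$ and $\nabla\omega_{12}$ are at most $Ca$ and $C\sqrt a$. By \eqref{eq:union}, replacing $\phi_3$ by $f_{123}$ in the first integral costs at most $C_Wa^{3/2}$. It remains to write $2f_{123}\nabla\omega_{123}=\nabla(1-f_{123}^2)$ and integrate by parts.
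\end{proof}

\subsection{Scattering in finite time}

Let $h_A=-\Delta+U_A$ on $X_{|A|}$, and let $\Phi_k^t=e^{-t(-\Delta+\cU_k)}1$ on $X_k$. The function $\Phi_k^t$ decreases to $\phi_k$ as $t\to\infty$. By \eqref{eq:union},
\begin{equation}\label{eq:Phi}
0\le\Phi_k^t-\phi_k=e^{-t(-\Delta+\cU_k)}(1-\phi_k)\le\sum_{A\subset[k]}e^{t\Delta}\omega_A.
\end{equation}
In the same way, $\Phi_k^t\le e^{-th_A}1\le f_A+e^{t\Delta}\omega_A$ for $A\subset[k]$.

\begin{lemma}\label{lem:time}
For $1\le r\le\sqrt t$ and $k\le4$,
\begin{gather}
\int(1-e^{-th_A}1)\le C\beta_At,\qquad\int U_Ae^{-th_A}1\le\beta_A\big(1+C\beta_At^{1-D/2}\big),\label{eq:time1}\\
\int\chi_r\,\cU_k(\Phi_k^t-\phi_k)\le Cr^{D_k-2}\big(at^{-1/2}+bt^{-2}\big).\label{eq:time2}
\end{gather}
\end{lemma}

\begin{proof}
We have $1-e^{-th_A}1=\int_0^te^{-sh_A}U_A\dd s$ and $e^{-sh_A}f_A=f_A$. Hence $\int f_A(1-e^{-th_A}1)=\beta_At$. Outside a ball of universal radius $f_A\ge1/2$, and inside it we use $1-e^{-th_A}1\le\omega_A$. This proves the first bound, in fact for all $t\ge1/2$.

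Since $s\mapsto\int e^{-sh_A}U_A$ is nonincreasing, it follows that $\int e^{-th_A/2}U_A\le C\beta_A$. Therefore
\[
\int U_Ae^{-th_A}1-\beta_A=\int(e^{-th_A/2}U_A)(e^{-th_A/2}\omega_A)\le C\beta_A^2t^{1-D/2}.
\]

Finally, $v_s=\Phi_k^s-\phi_k$ is nonincreasing in $s$ and solves $\cU_kv_s=\Delta v_s-\partial_sv_s$. Averaging over $s\in[t/2,t]$ gives $\int\chi_r\,\cU_kv_t\le\int(|\Delta\chi_r|+2\chi_r/t)v_{t/2}$. We conclude with \eqref{eq:Phi}.
\end{proof}

\section{Lower bound}\label{sec:lower}

In this section $L$ tends to infinity at fixed $\rho,V,W$. We write $E(n)=\inf\sigma(H_{n,L})$, with $E(0)=0$.

\subsection{A priori bounds on correlation functions}

Let $E^{\rm N}(n,\ell)$ be the ground state energy of $n$ particles in a cube of side $\ell$ with Neumann boundary conditions.

\begin{lemma}[Rough lower bound]\label{lem:rough}
If $M\ge1$, $M\rho\le16^{-3}$ and $M\rho\ell^3\ge1$, then
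\[
E^{\rm N}(n,\ell)\ge cM\mu\,(n-16M\rho\ell^3).
\]
\end{lemma}

\begin{proof}
Let $A=[k]$ with $k\in\{2,3\}$, and let $\lambda\ge8$. Consider a real $\psi\in H^1([0,\lambda]^{3k})$ with mean $\bar\psi$, and put $\mathcal E=\int|\nabla\psi|^2+U_A\psi^2$. For each centre of mass in the concentric cube of side $\lambda/2$, the variational principle \eqref{eq:ab} gives
\[
\beta_A\bar\psi^2\le\int_{X_k}\big|\nabla\big(\chi_{\lambda/8}(\bar\psi-\psi)\big)\big|^2+U_A\psi^2.
\]
We integrate over the centre of mass and use the Poincar\'e inequality $\|\psi-\bar\psi\|^2\le C\lambda^2\mathcal E$. This gives $\beta_A\bar\psi^2\lambda^3\le C\mathcal E$, and then $\beta_A\|\psi\|^2\le C\lambda^{D_k}\mathcal E$. Hence $E^{\rm N}(3,\lambda)\ge c(a\lambda^{-3}+b\lambda^{-6})$.

Divide the cube of side $\ell$ into at most $8M\rho\ell^3$ cells of side $\lambda$, with $\frac12\le\lambda(M\rho)^{1/3}\le1$. As the potentials are nonnegative, a cell with $j$ particles has energy at least $\lfloor j/3\rfloor E^{\rm N}(3,\lambda)\ge cM\mu(j-2)$. We sum over the cells.
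\end{proof}

For small $\rho$, the lemma and $E(n)\ge E^{\rm N}(n,L)$ show that $E(n)-\mu n\to\infty$ as $n\to\infty$. \emph{For the rest of this section, $N$ is a minimiser of $E(n)-\mu n$.} Then
\begin{equation}\label{eq:legendre}
e(\rho,V,W)\ge\mu\rho+\liminf_{L\to\infty}L^{-3}\big(E(N)-\mu N\big).
\end{equation}
Let $\Psi$ be the positive normalised ground state of $H_{N,L}$. It is unique, hence symmetric and translation invariant, and it lies in $W^{2,p}$ for all $p<\infty$. We write $\langle F\rangle=\int F\Psi^2$ and
\[
\rho_k(x_1,\dots,x_k)=\frac{N!}{(N-k)!}\int\Psi^2\dd x_{k+1}\cdots\mathrm dx_N,\qquad m_k=\sup\rho_k,
\]
with $\rho_k=0$ if $k>N$. We regard $\rho_k$ as a periodic function on $\R^{3k}$ or on $X_k$. Finally, let $\Gamma_s$ be the heat kernel of $\Lambda_L$. The smoothed density at the origin is $n_s=\sum_i\Gamma_s(x_i)$, and $\langle n_s\rangle=N/L^3$.

\begin{lemma}[Correlation functions]\label{lem:corr}
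Let $1\le k\le6$, let $\rho$ be small and let $L$ be large. Then, for all $s>0$,
\begin{gather}
m_k\le C\rho^k,\qquad\rho_k\le e^{2k\mu s}m_k(\Phi_k^s)^2,\label{eq:pointwise}\\
\int_{X_k}K_s\,(m_k-\rho_k)\le C\rho^k\big(\mu s+\rho^{-1}s^{-3/2}\big).\label{eq:flat}
\end{gather}
If $\rho^{-2/3}\le s\le\mu^{-1}$, then also
\begin{equation}\label{eq:moments}
e^{2k\mu s}m_k-C\rho^k\mu s\le\langle n_s^k\rangle\le\int_{X_k}K_s\rho_k+C\rho^{k-1}s^{-3/2}\le C\rho^k.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: subharmonicity.} In Steps 1 and 2 we may assume $k\le N$. The choice of $N$ gives $H_{N-k,L}\ge E(N)-k\mu$. Multiply the eigenvalue equation by $\Psi$ and integrate over the last $N-k$ particles. We get
\begin{equation}\label{eq:subharmonic}
\frac12\Delta\rho_k+k\mu\rho_k\ge\frac{N!}{(N-k)!}\int\Big(\sum_{i\le k}|\nabla_i\Psi|^2+\sum_{A\cap[k]\ne\emptyset}U_A\Psi^2\Big)\dd x_{k+1}\cdots\mathrm dx_N.
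\end{equation}
By Cauchy--Schwarz, the right-hand side is at least $|\nabla\sqrt{\rho_k}|^2+\cU_k\rho_k$. Hence $-\Delta\rho_k\le2k\mu\rho_k$ and $(-\Delta+\cU_k)\sqrt{\rho_k}\le k\mu\sqrt{\rho_k}$. The corresponding semigroups preserve positivity. This gives the second bound in \eqref{eq:pointwise}, as well as
\begin{equation}\label{eq:meanvalue}
\rho_k\le e^{2k\mu s}e^{s\Delta}\rho_k.
\end{equation}

\emph{Step 2: the bound on $m_k$.} Let $\Omega$ be a cube of side $\ell=\mu^{-1/2}$, and let $N_\Omega$ be the number of particles in it. Note that $\rho\ell^3\ge cY^{-1/2}\ge1$. Choose a smooth $0\le\psi\le1$ that equals $1$ on $\Omega$, is supported in the concentric cube $3\Omega$, and satisfies $|\Delta\psi|\le C\mu$. Integrate \eqref{eq:subharmonic} against $\psi(x_1)\cdots\psi(x_k)$, keeping only the terms that involve the first particle. By symmetry,
\[
\int\prod_{j=1}^{k-1}(N_\Omega-j)\sum_{i:\,x_i\in\Omega}\Big(|\nabla_i\Psi|^2+\sum_{A\ni i}U_A\Psi^2\Big)\le C\mu\langle N_{3\Omega}^k\rangle\le C\mu\langle N_\Omega^k\rangle.
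\]
The last step uses translation invariance. On the left, fix the set of particles in $\Omega$ and the positions of all the others. This shows that the left-hand side is at least $\langle E^{\rm N}(N_\Omega,\ell)\prod_{j=1}^{k-1}(N_\Omega-j)\rangle$. Lemma~\ref{lem:rough} now gives
\[
cM\big\langle N_\Omega^k\,\mathds 1_{\{N_\Omega\ge32M\rho\ell^3\}}\big\rangle\le C\langle N_\Omega^k\rangle.
\]
Taking for $M$ a large universal constant, we conclude that $\langle N_\Omega^k\rangle\le2(32M\rho\ell^3)^k$. By H\"older's inequality, the integral of $\rho_k$ over any product of $k$ cubes of side $\ell$ is at most $C(\rho\ell^3)^k$. Thus \eqref{eq:meanvalue} with $s=\ell^2$ gives $m_k\le C\rho^k$.

\emph{Step 3: flatness.} Let $\rho^{-2/3}\le s\le\mu^{-1}$. By H\"older's inequality and translation invariance,
\[
(e^{s\Delta}\rho_k)(y_1,\dots,y_k)\le\Big\langle\prod_{j=1}^k\sum_i\Gamma_s(x_i-y_j)\Big\rangle\le\langle n_s^k\rangle.
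\]
So $m_k\le e^{2k\mu s}\langle n_s^k\rangle$ by \eqref{eq:meanvalue}, which gives the first inequality in \eqref{eq:moments}. Now expand $n_s^k$. The terms with $k$ distinct indices have expectation $(e^{s\Delta}\rho_k)(0)=\int K_s\rho_k$. Those with $j<k$ distinct indices contribute at most $C\rho^js^{-3(k-j)/2}$. This proves the rest of \eqref{eq:moments}, and hence \eqref{eq:flat} in this range of $s$. For the other values of $s$, \eqref{eq:flat} follows from $m_k\le C\rho^k$.
\end{proof}

\subsection{Ground state representation}

Fix $T$ with $\rho^{-2/3}\le T\le\mu^{-1}$. We truncate the scattering solutions with the heat flow, by setting
\[
u_A=\int_0^Te^{s\Delta}g_A\dd s,\qquad j_A=1-u_A=f_A+e^{T\Delta}\omega_A,\qquad\xi_A=\nabla\log j_A.
\]
Then $f_A\le j_A\le1$ and $\int|\nabla u_A|\le C\beta_A\sqrt T$. By \eqref{eq:heat}, $|\nabla u_A|\le C\eta_A$. Moreover,
\begin{equation}\label{eq:jA}
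\frac{\Delta j_A}{j_A}=\hat U_A-p_A,\qquad\text{where}\quad\hat U_A=\frac{g_A}{j_A}\le U_A,\quad p_A=\frac{e^{T\Delta}g_A}{j_A}.
\end{equation}
Let $\bar m_k=e^{2k\mu T}m_k\le C\rho^k$. Since $\Phi_k^T\le j_A$, the bound \eqref{eq:pointwise} gives
\begin{equation}\label{eq:jj}
\rho_k\le\bar m_k\,j_Aj_B\qquad\text{for }A,B\subset[k],\ k\le6.
\end{equation}
This compensates for the denominators in $\xi_A$ and $p_A$.

To place $u_A$ and $e^{s\Delta}g_A$, $s\le T$, on the torus, we multiply them by $\chi_{L/100}(x_A)$. Expectations are then computed from
\[
L^{-3}\Big\langle\sum_{i_1,\dots,i_k\text{ distinct}}F(x_{i_1},\dots,x_{i_k})\Big\rangle=\int_{X_k}F\rho_k,
\]
which holds for $F$ supported in $\{|x|\le L/10\}$. The functions that we cut off have Gaussian decay, together with their derivatives, and $\rho_k$ is bounded uniformly in $L$. The cut-off therefore changes each expectation per unit volume by $o(1)$ as $L\to\infty$. We omit it and these errors from the notation.

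Let $\xi=\sum_A\xi_A$, a vector field on $\Lambda_L^N$. Integration by parts gives $\|(\nabla-\xi)\Psi\|^2=\|\nabla\Psi\|^2+\langle\diver\xi+|\xi|^2\rangle$. Hence, by \eqref{eq:jA},
\begin{equation}\label{eq:representation}
L^{-3}E(N)\ge\cI+\cD-\cJ_1-\cJ_2,
\end{equation}
where
\[
\cI=\frac1{L^3}\Big\langle\sum_Ap_A\Big\rangle,\qquad
\cD=\frac1{L^3}\|(\nabla-\xi)\Psi\|^2,\qquad
\cJ_m=\frac1{L^3}\Big\langle\sum_{\substack{A\ne B\\|A\cap B|=m}}\xi_A\cdot\xi_B\Big\rangle.
\]

\begin{lemma}[First order estimates]\label{lem:first}
We have
\[
\cI\ge\langle e_0(n_T)\rangle-C\mu\big(T^{-3/2}+\rho T^{-1}\big),\qquad|\cJ_1|\le C\rho\mu^2T,\qquad|\cJ_2|\le C\rho^{3/2}\mu.
\]
\end{lemma}

\begin{proof}
Since $j_A\le1$, we have $\cI\ge\sum_{k=2,3}\frac1{k!}\int g_{[k]}\,e^{T\Delta}\rho_k$. The function $e^{T\Delta}\rho_k$ is permutation invariant, and $0$ is the only permutation invariant vector in $X_k$. Its gradient therefore vanishes at the origin. Its Hessian is bounded by $C\rho^k/T$. By \eqref{eq:moments}, on the support of $g_{[k]}$,
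\[
e^{T\Delta}\rho_k\ge\langle n_T^k\rangle-C\rho^{k-1}T^{-3/2}-C\rho^kT^{-1}.
\]
As $\beta_A\rho^{|A|-1}\le2\mu$, the first claim follows.

By \eqref{eq:jj}, $\rho_k|\xi_A||\xi_B|\le C\rho^k|\nabla u_A||\nabla u_B|$ for $k=|A\cup B|$. If $|A\cap B|=1$ the integral factorises, which gives the bound on $\cJ_1$. Finally, \eqref{eq:principal} gives $|\cJ_2|\le C(\rho^3\sqrt{ab}+\rho^4b)\le C\rho^{3/2}\mu$.
\end{proof}

This is enough for the leading order. In the next two subsections we assume $a\le C_0\rho$, so that $\mu\le C\rho^2$, and we take
\begin{equation}\label{eq:parameters}
T=\rho^{-26/19},\qquad S=\rho^{-10/19},\qquad r=\rho^{-1/15}.
\end{equation}

\subsection{Links with one common particle}

\begin{lemma}\label{lem:J1}
If $a\le C_0\rho$ and \eqref{eq:parameters} holds, then $\cJ_1\le C\rho^{4+1/19}$.
\end{lemma}

\begin{proof}
\emph{Step 1: removal of the short scales.} Write $g_A^s=e^{s\Delta}g_A$ and $y_A=\int_S^Tg_A^s\dd s$, and let $\xi_A'=\xi_A+\nabla y_A$. Then
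\[
j_A\xi_A'=-\nabla(u_A-y_A)-u_A\nabla y_A.
\]
The first term has $L^1$ norm at most $C\beta_A\sqrt S$. By \eqref{eq:heat} and $u_A\le\omega_A$, the $L^1$ norm of the second is at most $C\beta_A^2\int_S^Ts^{(1-D)/2}\dd s\le C\beta_A$. For pairs we used $a\log T\le C$ here. Now
\[
\xi_A\cdot\xi_B-\nabla y_A\cdot\nabla y_B=\xi_A'\cdot\xi_B-\nabla y_A\cdot\xi_B'.
\]
By \eqref{eq:jj} and factorisation, replacing $\xi_A\cdot\xi_B$ by $\nabla y_A\cdot\nabla y_B$ in $\cJ_1$ costs at most $C\rho\mu^2\sqrt{ST}$.

We then complete the square by adding the terms with $|A\cap B|\ge2$. Those with $A=B$ are nonnegative. For the others, the second bound in \eqref{eq:heat} gives
\[
\int|\nabla y_A||\nabla y_B|\le C\beta_A\beta_B\int_{\R^3}(\sqrt S+|x|)^{-4}\dd x\le C\beta_A\beta_BS^{-1/2}.
\]
Therefore
\begin{equation}\label{eq:J1square}
\cJ_1\le L^{-3}\Big\langle\Big|\sum_A\nabla y_A\Big|^2\Big\rangle+C\rho^5\sqrt{ST}+C\rho^4S^{-1/2}.
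\end{equation}

\emph{Step 2: one scale at a time.} For $k\in\{2,3\}$ and $S\le s\le T$, we claim that
\begin{equation}\label{eq:onescale}
L^{-3}\Big\langle\Big|\sum_{|A|=k}\nabla g_A^s\Big|^2\Big\rangle\le\frac{C\rho\mu^2}{s}\Big(\mu s+\frac1{\rho s^{3/2}}+\frac1{\rho^2s^3}\Big).
\end{equation}
The left-hand side is a linear combination, with universal coefficients, of the integrals $\int\nabla g_A^s\cdot\nabla g_B^s\,\rho_{2k-m}$, where $m=|A\cap B|\in\{1,\dots,k\}$. For $m\ge2$, \eqref{eq:heat} bounds such an integral by
\[
C\beta_A^2s^{-1}\rho^{2k-m}\int_{X_m}K_{2s}^2\le C\rho\mu^2s^{-1}(\rho s^{3/2})^{1-m}.
\]
For $m=1$, say $A\cap B=\{1\}$, we have $\int\nabla g_A^s\cdot\nabla g_B^s=|\int_{X_k}\nabla_1g_A^s|^2=0$. We may thus replace $\rho_{2k-1}$ by $\rho_{2k-1}-m_{2k-1}$. On $X_{2k-1}$ we have $K_{2s}(x_A)K_{2s}(x_B)\le CK_{Cs}(x)$. By \eqref{eq:heat} and \eqref{eq:flat}, the integral is at most
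\[
C\beta_A^2s^{-1}\int K_{Cs}\,(m_{2k-1}-\rho_{2k-1})\le C\rho\mu^2s^{-1}\big(\mu s+\rho^{-1}s^{-3/2}\big).
\]
This proves \eqref{eq:onescale}.

We take square roots in \eqref{eq:onescale}, integrate over $s$ and use Minkowski's inequality. The first term in \eqref{eq:J1square} is then at most $C\rho\mu^2(\mu T^2+\rho^{-1}S^{-1/2}+\rho^{-2}S^{-2})$. Altogether,
\[
\cJ_1\le C\big(\rho^7T^2+\rho^4S^{-1/2}+\rho^3S^{-2}+\rho^5\sqrt{ST}\big)\le C\rho^{4+1/19}.\qedhere
\]
\end{proof}

\subsection{Dyson lemma for clusters}

\begin{lemma}[Dyson lemma for clusters of three and four particles]\label{lem:dyson}
If $a\le C_0\rho$ and \eqref{eq:parameters} holds, then
\[
\cD-\cJ_2\ge-\frac12\kappa\,\bar m_3-\frac12\gamma\,\bar m_4-C\rho^{4+1/15}.
\]
\end{lemma}

\begin{proof}
Throughout, $Q$ is a set of $k\in\{3,4\}$ labels. We write $\phi_Q,w_Q,\chi_Q$ for $\phi_k,w_k,\chi_r$ evaluated at the particles of $Q$. By Lemma~\ref{lem:overlap} and the choice of $r$,
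\begin{equation}\label{eq:sizes}
\rho^k\delta_k(r)\le C\rho^{4+1/15},\qquad\rho^{k+1}\Big(d_k+\delta_k(r)+\int_{|x|\le2r}\Theta_k\Big)\le C\rho^{9/2}.
\end{equation}

\emph{Step 1: a vector field for each cluster.} Define
\[
\hat\phi_Q=\phi_Q+\sum_{A\subset Q}e^{T\Delta}\omega_A=1-\sum_{A\subset Q}u_A+w_Q,\qquad\xi^Q=\sum_{A\subset Q}\xi_A,\qquad\zeta_Q=\nabla\log\hat\phi_Q-\xi^Q.
\]
Since $\phi_Q\le f_A$, we have $\phi_Qj_A\le f_A\hat\phi_Q$, and so $U_A\phi_Q\le\hat U_A\hat\phi_Q$. Each $e^{T\Delta}\omega_A$ is superharmonic. Hence $\Delta\hat\phi_Q\le\sum_{A\subset Q}\hat U_A\hat\phi_Q$. With \eqref{eq:jA}, this gives
\begin{equation}\label{eq:riccati}
\begin{split}
-\diver\zeta_Q-2\zeta_Q\cdot\xi^Q-|\zeta_Q|^2&=\diver\xi^Q+|\xi^Q|^2-\frac{\Delta\hat\phi_Q}{\hat\phi_Q}\\
&\ge\sum_{\substack{A,B\subset Q\\A\ne B}}\xi_A\cdot\xi_B-\sum_{A\subset Q}p_A.
\end{split}
\end{equation}
To estimate $\zeta_Q$, we write
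\[
\zeta_Q=\frac{\nabla w_Q}{\hat\phi_Q}+\sum_{A\subset Q}\frac{j_A-\hat\phi_Q}{j_A\hat\phi_Q}\nabla j_A.
\]
Here $j_A-\hat\phi_Q$ is the difference of $f_A-\phi_Q$ and $\sum_{B\ne A}e^{T\Delta}\omega_B$, and both lie between $0$ and $\sum_{B\ne A}\omega_B$. Let $Q=[k]$ and $k\le l\le6$. By \eqref{eq:Phi} we have $\Phi_l^T\le\min(j_A,\hat\phi_Q)$, so \eqref{eq:pointwise} gives $\rho_l\le\bar m_l\,j_A\hat\phi_Q$. Thus, where $|x_Q|\le2r$,
\begin{equation}\label{eq:zeta}
\rho_l|\zeta_Q|\le\bar m_l\big(|\nabla w_k|+Cr\Theta_k\big).
\end{equation}

\emph{Step 2: distribution of the kinetic energy.} On the support of $\chi_Q$, let $\theta_Q$ be the indicator that all particles outside $Q$ are at distance at least $10r$ from the centre of mass $\bar x_Q$. Suppose that $Q$ and $Q'$ intersect, that $\chi_Q\chi_{Q'}\ne0$ and that $i\in Q'\setminus Q$. Then $|x_i-\bar x_Q|\le6r$, so $\theta_Q=0$. The sets $Q$ with $\theta_Q\chi_Q\ne0$ are therefore pairwise disjoint, and
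\[
|(\nabla-\xi)\Psi|^2\ge\sum_Q\theta_Q\chi_Q\big(2\Psi\,\zeta_Q\cdot(\nabla-\xi)\Psi-|\zeta_Q|^2\Psi^2\big).
\]
The field $\zeta_Q$ acts only on the relative coordinates of $Q$, and $\theta_Q$ does not depend on them. We integrate by parts in these coordinates and use \eqref{eq:riccati}. This gives
\begin{equation}\label{eq:dyson}
\begin{split}
L^3\cD\ge\sum_Q\Big\langle\theta_Q\Big(&\chi_Q\sum_{\substack{A,B\subset Q\\A\ne B}}\xi_A\cdot\xi_B-|\nabla\chi_Q||\zeta_Q|\\
&-\chi_Q\sum_{A\subset Q}p_A-2\chi_Q|\zeta_Q|\sum_{\substack{A\not\subset Q\\A\cap Q\ne\emptyset}}|\xi_A|\Big)\Big\rangle.
\end{split}
\end{equation}

\emph{Step 3: the four terms of \eqref{eq:dyson}, per unit volume.} Each couple in $\cJ_2$ is principal in exactly one set, namely $Q=A\cup B$. The first term therefore differs from $\cJ_2$ by the non-principal couples, and by the principal ones weighted with
\[
1-\theta_Q\chi_Q\le1-\chi_Q+\chi_Q\sum_{i\notin Q}\mathds 1_{\{|x_i-\bar x_Q|<10r\}}.
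\]
By \eqref{eq:jj}, Lemma~\ref{lem:overlap} and \eqref{eq:sizes}, the difference is at most
\[
C\sum_{k=3,4}\Big(\rho^k\delta_k(r)+\rho^{k+1}r^3\int_{|x|\le2r}\Theta_k\Big)\le C\rho^{4+1/15}.
\]

By \eqref{eq:zeta}, \eqref{eq:flux} and \eqref{eq:shell}, the second term has modulus at most
\[
\sum_{k=3,4}\frac{\bar m_k}{k!}\big(d_k+C\delta_k(r)\big)\le\frac12\kappa\,\bar m_3+\frac12\gamma\,\bar m_4+C\rho^{4+1/15}.
\]

By \eqref{eq:jj}, $\rho_kp_A\le C\rho^3T^{-3/2}\le C\rho^5$. The third term is thus $\mathcal O(\rho^5r^9)=\mathcal O(\rho^{4+2/5})$.

In the fourth term, isolation forces $|x_A|\ge r$. Hence $j_A\ge1/2$ and $|\xi_A|\le2|\nabla u_A|$. We apply \eqref{eq:zeta} with $l=|Q\cup A|\le6$ and integrate first over the particles of $A\setminus Q$, each of which carries a factor $\rho$. If $|A\cap Q|=1$, this gives $C\rho^{|A|-1}\beta_A\sqrt T\le C\rho$. If $|A\cap Q|=2$, it gives $C\rho$ by the last bound in \eqref{eq:eta}. By \eqref{eq:flux} and \eqref{eq:sizes}, the fourth term has modulus at most
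\[
C\sum_{k=3,4}\rho^{k+1}\int\chi_r\big(|\nabla w_k|+r\Theta_k\big)\le Cr\rho^{9/2}\le C\rho^{4+1/15}.\qedhere
\]
\end{proof}

\subsection{Proof of the lower bounds in Theorem~\ref{th:main}}

\begin{proof}
For $n\ge0$ we have
\[
e_0(n)-e_0(\rho)-\mu(n-\rho)=(n-\rho)^2\Big(4\pi a+\frac b6(n+2\rho)\Big)\ge\frac\fa3(n-\rho)^2.
\]
Let $v=\langle(n_T-\rho)^2\rangle^{1/2}$, and recall that $\langle n_T\rangle=N/L^3$. By \eqref{eq:representation} and Lemma~\ref{lem:first},
\begin{equation}\label{eq:master}
\mu\rho+\frac{E(N)-\mu N}{L^3}\ge e_0(\rho)+\frac\fa3v^2+\cD-\cJ_1-\cJ_2-C\mu\big(T^{-3/2}+\rho T^{-1}\big).
\end{equation}

For (i), take $T=(\rho\mu)^{-2/5}$. Then $\mu T=\rho^{-1}T^{-3/2}\le CY^{1/5}$, so this choice is admissible. Also $T^{-1}\le C\rho^{4/5}$. We drop $v^2$ and $\cD$, and bound $\cJ_1,\cJ_2$ by Lemma~\ref{lem:first}. The right-hand side of \eqref{eq:master} is then at least $e_0(\rho)-C\rho\mu(Y^{1/5}+\rho^{1/2})$. Since $\rho\mu\le3e_0(\rho)$, the lower bound in \eqref{eq:first} follows from \eqref{eq:legendre}.

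For (ii), take the parameters \eqref{eq:parameters}. The last term of \eqref{eq:master} is $\mathcal O(\rho^{4+1/19})$. For $k\in\{3,4\}$, \eqref{eq:moments} and Cauchy--Schwarz give
\[
\bar m_k\le\langle n_T^k\rangle+C\rho^k\mu T\le\rho^k+C\rho^{k-1}v+C\rho^{k+12/19}.
\]
Recall that $\kappa\le Ca$ and $\gamma\le Cb$. By Lemmas~\ref{lem:J1} and~\ref{lem:dyson}, the right-hand side of \eqref{eq:master} is at least
\[
e_0(\rho)-\frac12\kappa\rho^3-\frac12\gamma\rho^4+\fa\Big(\frac{v^2}3-C\rho^2v\Big)-C\rho^{4+1/19}.
\]
The term containing $v$ is at least $-C\fa\rho^4\ge-C\rho^5$. With \eqref{eq:legendre}, this proves the lower bound in \eqref{eq:second}.
\end{proof}

\section{Upper bound}\label{sec:upper}

In this section $L\ge\rho^{-1}$ and $N=\rho L^3$. We take $\tau=\rho^{-2/3}$, so that
\begin{equation}\label{eq:tau}
\mu\tau+a\tau^{-1/2}+b\tau^{-2}\le CY^{1/3}.
\end{equation}
We write $H=H_{N,L}$, $E=\inf\sigma(H)$ and $\Phi_k=\Phi_k^\tau$.

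\begin{proof}[Proof of the upper bounds in Theorem~\ref{th:main}]
The trial state $e^{-\tau H/2}1$ gives
\begin{equation}\label{eq:trial}
E\le\frac{\langle H1,e^{-\tau H}1\rangle}{\langle1,e^{-\tau H}1\rangle}=\frac{\int\sum_AU_A\,e^{-\tau H}1}{\int e^{-\tau H}1}.
\end{equation}

\emph{Step 1: a gas of paths.} Let $\bW$ be the Wiener measure on paths $\sx:[0,\tau]\to\Lambda_L$, with generator $\Delta$ and with $\sx(0)$ distributed according to Lebesgue measure. For $n$ paths, let $\cS_A$ be the time integral of $U_A$ along the paths in $A$. Put
\[
\cS=\sum_{A\subset[n]}\cS_A,\qquad Z_n=\int e^{-\cS}\dd\bW^n,\qquad Z_0=1.
\]
Let $\E_n$ be the expectation for the probability measure $Z_n^{-1}e^{-\cS}\dd\bW^n$. By the Feynman--Kac formula, the right-hand side of \eqref{eq:trial} is the $\E_N$-expectation of $\sum_AU_A$ at time zero.

Since $\cS_A\ge0$, we have $Z_n\le L^3Z_{n-1}$. We claim that
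\begin{equation}\label{eq:activity}
NZ_{n-1}/Z_n\le z\coloneqq\rho(1+C_1\mu\tau)\le2\rho\qquad(1\le n\le N)
\end{equation}
for a universal $C_1$ and small $\rho$. Suppose that this holds for all indices below $n$. Then the $j$-path correlation density of $\E_{n-1}$ with respect to $\bW^j$ is at most $N^jZ_{n-1-j}/Z_{n-1}\le z^j$. Add one more path $\sx_1$, and let $\cS(\sx_1|\cdot)$ be the sum of the $\cS_A$ that involve it. We use $e^{-\sum t_i}\ge1-\sum(1-e^{-t_i})$ for $t_i\ge0$ and obtain
\begin{equation}\label{eq:insertion}
\E_{n-1}e^{-\cS(\sx_1|\cdot)}\ge1-q(\sx_1),
\end{equation}
where
\[
q(\sx_1)=2\rho\int(1-e^{-\cS_{12}})\dd\bW(\sx_2)+2\rho^2\iint(1-e^{-\cS_{123}})\dd\bW(\sx_2)\dd\bW(\sx_3).
\]
We apply the same elementary inequality to the periodic images of the potentials, and unfold the integrals over the starting points. By \eqref{eq:time1}, the average of $q$ over paths with any given starting point is at most $C\mu\tau$, with $C$ independent of $C_1$. Integrating \eqref{eq:insertion} gives $Z_n\ge L^3Z_{n-1}(1-C\mu\tau)$. This proves \eqref{eq:activity} by induction. Moreover, \eqref{eq:insertion} and $Z_n\le L^3Z_{n-1}$ show that the one-path density of $\E_n$ is at least $nL^{-3}(1-q)$.

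\emph{Step 2: the leading order.} For $k\in\{2,3\}$, let $\cS'$ be the sum of the $\cS_A$ over the links that meet both $[k]$ and its complement. By symmetry and \eqref{eq:activity},
\begin{equation}\label{eq:pathenergy}
E\le\sum_{k=2,3}\frac{z^k}{k!}\int U_{[k]}(x)\,e^{-\cS(\sx_1,\dots,\sx_k)}\,\E_{N-k}\big[e^{-\cS'}\big]\dd\bW^k,
\end{equation}
where $x=(\sx_1(0),\dots,\sx_k(0))$. At fixed $x$, denote the average of $e^{-\cS(\sx_1,\dots,\sx_k)}$ by $\Phi_k^{\rm per}(x)$. Periodisation increases the potentials, so $\Phi_k^{\rm per}\le\Phi_k$. Using $e^{-\cS'}\le1$, \eqref{eq:time1} and \eqref{eq:tau}, we find
\[
\frac E{L^3}\le\sum_{k=2,3}\frac{z^k}{k!}\int_{X_k}U_{[k]}\Phi_k\le e_0(\rho)(1+CY^{1/3}).
\]
This is the upper bound in \eqref{eq:first}.

\emph{Step 3: the effect of one more path.} Assume now that $a\le C_0\rho$, so that $Y^{1/3}\le C\rho^{4/3}$. Let $r=\rho^{-1/15}$. Fix $\sx_1,\dots,\sx_k$ with $U_{[k]}(x)\ne0$, and define
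\[
\vartheta(\sx)=\chi_r\big(x,\sx(0)\big)\Big(1-e^{-\cS(\sx_1,\dots,\sx_k,\sx)+\cS(\sx_1,\dots,\sx_k)}\Big)\in[0,1].
\]
We drop from $\cS'$ the links with two particles outside $[k]$. Then
\[
e^{-\cS'}\le\prod_{i>k}\big(1-\vartheta(\sx_i)\big)\le1-\sum_{i>k}\vartheta(\sx_i)+\sum_{k<i<j}\vartheta(\sx_i)\vartheta(\sx_j).
\]
The function $\vartheta$ vanishes unless $\sx(0)$ lies in a ball of radius $Cr$. Hence $\int\vartheta\dd\bW\le Cr^3$ and $\int\vartheta q\dd\bW\le Cr^3\mu\tau$. The bounds of Step 1 on the one-path and two-path densities give
\[
\E_{N-k}\big[e^{-\cS'}\big]\le1-\rho\int\vartheta\dd\bW+C\big(\rho r^3\mu\tau+r^3L^{-3}+\rho^2r^6\big)\le1+C\rho^{4/3}-\rho\int\vartheta\dd\bW.
\]
Multiply the right-hand side by $e^{-\cS(\sx_1,\dots,\sx_k)}$ and average at fixed $x$. The result is
\[
\Big(1+C\rho^{4/3}-\rho\int\chi_r(x,y)\dd y\Big)\Phi_k^{\rm per}(x)+\rho\int\chi_r(x,y)\Phi_{k+1}^{\rm per}(x,y)\dd y.
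\]
The bracket is positive because $\rho r^3$ is small. We may therefore replace both periodic functions by the larger functions $\Phi_k$ and $\Phi_{k+1}$. We insert this in \eqref{eq:pathenergy} and use $\rho\le z\le\rho(1+C\rho^{4/3})$, $\Phi_{k+1}\le\Phi_k$ and $\rho^k\int U_{[k]}\Phi_k\le C\rho^3$. This gives
\begin{equation}\label{eq:twoterms}
\frac E{L^3}\le\sum_{k=2,3}\frac{\rho^k}{k!}\Big(\int_{X_k}U_{[k]}\Phi_k-\rho\int_{X_{k+1}}\chi_rU_{[k]}(\Phi_k-\Phi_{k+1})\Big)+C\rho^{13/3}.
\end{equation}

\emph{Step 4: identification of the coefficients.} Lemma~\ref{lem:time}, \eqref{eq:tau} and $\Phi_k\ge\phi_k$ yield
\begin{gather*}
\int V_{12}\Phi_2\le8\pi a(1+C\rho^{4/3}),\qquad\int W_{123}\Phi_3\le b-\int W_{123}(f_{123}-\phi_3)+C\rho^{4/3},\\
\int\chi_rU_{[k]}(\Phi_k-\Phi_{k+1})\ge\int\chi_rU_{[k]}(\phi_k-\phi_{k+1})-Cr^{3k-2}\rho^{4/3}.
\end{gather*}
Since $\phi_2=f_{12}$, permutation symmetry gives
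\[
\int_{X_3}W_{123}(f_{123}-\phi_3)+3\int_{X_3}\chi_rV_{12}(\phi_2-\phi_3)=\int_{X_3}\chi_r\sigma_3.
\]
In the same way, on $X_4$,
\[
4\int\chi_rW_{123}(\phi_3-\phi_4)=\int\chi_r\sigma_4-4\int\chi_rW_{123}(f_{123}-\phi_3)-6\int\chi_rV_{12}(f_{12}-\phi_4).
\]
The last two integrals are at most $Car^6$. Indeed, $\int_{X_3}W_{123}(f_{123}-\phi_3)\le\int\chi_{10}\sigma_3\le Ca$ by \eqref{eq:mass}, and $V_{12}(f_{12}-\phi_4)\le g_{12}$. Thus \eqref{eq:twoterms} becomes
\[
\frac E{L^3}\le e_0(\rho)-\frac{\rho^3}6\int\chi_r\sigma_3-\frac{\rho^4}{24}\int\chi_r\sigma_4+C\big(\rho^{13/3}r^4+\rho^{16/3}r^7+\rho^5r^6\big).
\]
The error term is $\mathcal O(\rho^{4+1/15})$. By \eqref{eq:mass} and the first bound in \eqref{eq:sizes},
\[
\frac E{L^3}\le e_0(\rho)-\frac12\kappa\rho^3-\frac12\gamma\rho^4+C\rho^{4+1/15}.
\]
This proves the upper bound in \eqref{eq:second} and completes the proof of Theorem~\ref{th:main}.
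\end{proof}

\end{document}
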